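# The Cyclic and Facial Coloring Conjectures hold for large parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all sufficiently large $\ell$, every plane graph has an $\ell$-facial vertex coloring with $3\ell+1$ colors, as conjectured by Král', Madaras and Škrekovski. The best previous bound was $\lfloor 7\ell/2\rfloor+6$. We also prove Borodin's Cyclic Coloring Conjecture for all sufficiently large maximum face sizes. Both bounds are sharp, and both follow from one theorem.

## 1. Introduction

Plane graphs are finite and may have loops and parallel edges. A *facial walk* is a subwalk of a closed boundary walk of a face.

### Previous results

A *cyclic coloring* gives distinct colors to any two vertices incident with a common face. The notion is due to Ore and Plummer [14]. Let $\Delta^*$ be the largest number of vertices incident with a face. The **Cyclic Coloring Conjecture** of Borodin [3] states that $\lfloor 3\Delta^*/2\rfloor$ colors suffice.

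The conjecture is known for $\Delta^*=3$ (the Four Color Theorem), for $\Delta^*=4$ (Borodin [3]) and for $\Delta^*=6$ (Hebdige and Král' [6]). The best general bounds are $\lceil 5\Delta^*/3\rceil$, by Sanders and Zhao [15], and $(3/2+o(1))\Delta^*$, by Amini, Esperet and van den Heuvel [1]. Lu and Wang [11] recently proved Wegner's conjecture on squares of planar graphs for large maximum degree. Applied to the vertex–face incidence graph, their theorem gives $\lfloor 3\Delta^*/2\rfloor+1$ colors when $\Delta^*$ is large and no vertex lies on more than $\Delta^*$ faces.

An *$\ell$-facial coloring* gives distinct colors to any two distinct vertices joined by a facial walk with at most $\ell$ edges. Here faces may be arbitrarily long. The **Facial Coloring Conjecture** of Král', Madaras and Škrekovski [9] states that $3\ell+1$ colors suffice. It is known only for $\ell=1$. The best general bound is $\lfloor 7\ell/2\rfloor+6$, by Havet, Král', Sereni and Škrekovski [5], so even the asymptotic form of the conjecture was open. The weaker edge version is known for $\ell\le2$ [12] and for $\ell=3$ (Horňák, Lužar and Štorgel [7]).

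### New results

**Theorem 1.** *There is an integer $D_0$ such that the following holds for every integer $D\ge D_0$. Every connected plane graph has a vertex coloring with at most $\lfloor 3D/2\rfloor$ colors in which two distinct vertices get distinct colors whenever*

* *they lie on a common face that is incident with at most $D$ vertices, or*
* *they are joined by a facial walk with at most $\lceil D/2\rceil-1$ edges.*

**Corollary 2.**

1. *If $2\ell+1\ge D_0$, then every plane graph has an $\ell$-facial coloring with $3\ell+1$ colors.*
2. *Every plane graph with $\Delta^*\ge D_0$ has a cyclic coloring with $\lfloor 3\Delta^*/2\rfloor$ colors.*

*Proof.* For (1), apply Theorem 1 to each component with $D=2\ell+1$. For (2), add edges between components until the graph is connected. This does not change the vertex set of any face. Then take $D=\Delta^*$. ∎

Applying (1) to medial graphs also proves the edge version for large $\ell$, which answers Problem 1 of [7].

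A standard example shows that both bounds are sharp. In a triangular prism, replace the three edges between the triangles by paths with $\lfloor D/2\rfloor$, $\lfloor D/2\rfloor$ and $\lceil D/2\rceil$ vertices. There are $\lfloor 3D/2\rfloor$ vertices, and any two share a face of length at most $D$.

The constant $D_0$ is effective but very large, and we do not compute it. We make no claim about the remaining, smaller values of $\ell$ and $\Delta^*$.

### Method and credit

Our starting point is a dichotomy used in [7], which builds on the use of Hall's theorem in [5]. Either two distant elements of a long face can be given the same color, or their lists differ so much that Hall's theorem applies. We iterate this dichotomy in Lemma 8 to exclude the nearly extremal configurations. We also extend the color-permutation argument of [7] from cut vertices to 2-edge-cuts. For cyclic colorings, a reduction of 2-cuts appears in [8].

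Following [1, 4], we then recolor a large set of vertices chosen by a density condition. Lu and Wang [11] likewise treat dense triangles separately before such a step. Those papers use list edge-coloring and the matching polytope. These tools do not apply to long faces, where the conflict graph is not a line graph.

We replace them by Lemma 3, in which the step "give two non-conflicting vertices the same color" becomes a weighted exchange argument. The lemma is in the spirit of the fractional version of Reed's conjecture [13], and its charging scheme is inspired by Berman's analysis of local search [2].

### Standard tools

Besides the minimax theorem and Hall's theorem, we use the following facts.

**(H)** Suppose some ordered pairs from a set of $m$ colors are forbidden. Then either there is a permutation $\pi$ such that no pair $(\alpha,\pi(\alpha))$ is forbidden, or there are nonempty sets $A,B$ of colors with $|A|+|B|\ge m+1$ such that all pairs in $A\times B$ are forbidden. This follows directly from Hall's theorem.

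**(S)** There is an absolute constant $c$ such that, for every $M\ge1$, every planar graph on $m$ vertices has a set of at most $cm/\sqrt M$ vertices whose removal leaves components with at most $M$ vertices each (Lipton and Tarjan [10]).

**(C)** If $Y$ is a sum of independent $\{0,1\}$-valued variables, $\mathbb EY=m$ and $0<\delta<1$, then $\Pr(Y\le(1-\delta)m)\le e^{-\delta^2m/2}$ (Chernoff's bound).

We write $x^+=\max(x,0)$.

## 2. A fractional list-coloring lemma

In a simple graph $J$, a *full pair* is a pair $(K,T)$ of vertex sets with $K\subseteq T$ such that every vertex of $K$ is adjacent to all other vertices of $T$. Call $J$ *$q$-thin* if $|K|+|T|\le2q$ for every full pair in which $T$ is contained in the open neighborhood of a vertex. This property passes to induced subgraphs.

Let $e(H)$ denote the number of edges with both ends in a vertex set $H$, and put
$$\gamma=\frac{25}{23}.$$

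**Lemma 3.** *Let $J$ be a nonempty $q$-thin graph with a finite list $L(v)$ of colors at each vertex, and let $\tau>0$. Suppose that every nonempty $H\subseteq V(J)$ satisfies*
$$\sum_{v\in H}|L(v)|\ \ge\ \tau\Big(\gamma\, e(H)+\big(1+\tfrac q2\big)|H|\Big).\tag{1}$$
*Then for each color $\alpha$ there is a random independent set $S_\alpha\subseteq U_\alpha:=\{v:\alpha\in L(v)\}$ such that every vertex $v$ satisfies $\sum_\alpha\Pr(v\in S_\alpha)\ge\tau$.*

*Proof.* **Two inequalities.** For $t>0$ define
$$\psi(t)=\begin{cases}1-t/2,&t\le1,\\ 1/(1+t),&t\ge1.\end{cases}$$
For $t\ge1$ we have $\psi(t)+\psi(1/t)=1+\frac{t-1}{2t(t+1)}$. The last fraction is at most $2/23$, because $4t^2-19t+23$ has negative discriminant. Hence
$$\psi(t)+\psi(1/t)\le\gamma\qquad(t>0).\tag{2}$$
We also have
$$\frac1z\le\psi(t)+\frac12(1+t-z)^+\qquad\big(z\ge\max(1,t)\big).\tag{3}$$
For $z\ge1+t$, this follows from $\psi(t)\ge1/(1+t)$. By convexity of $1/z$, it remains to check $z=\max(1,t)$. If $t\le1$, equality holds there. If $t\ge1$, the inequality reads $\frac1{t(t+1)}\le\frac12$, which is true.

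**Duality.** Write $p(v)=\sum_\alpha\Pr(v\in S_\alpha)$. Consider the game with payoff $\sum_v w(v)p(v)$, in which the maximizer chooses the distributions of the sets $S_\alpha$ and the minimizer chooses a probability vector $w$ on $V(J)$. By the minimax theorem it has a saddle point. Fix one, and put
$$H=\{v:w(v)>0\},\qquad \tau^*=\min_v p(v).$$
Then $p(v)=\tau^*$ for all $v\in H$. Moreover, with probability one, each $S_\alpha$ is an independent subset of $U_\alpha$ of maximum $w$-weight. We must show that $\tau^*\ge\tau$.

**Charging.** Fix a color $\alpha$ and such an outcome of $S_\alpha$. Put $U=U_\alpha\cap H$ and $S=S_\alpha\cap H$. Then $S$ is a maximum-weight independent subset of $U$.

For $x\in U\setminus S$, let $W(x)$ be the total weight of the neighbors of $x$ in $S$. By maximality, $W(x)\ge w(x)>0$. Let $x$ send the charge $w(s)/W(x)$ to each neighbor $s\in S$. Thus $x$ sends a total of 1.

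Fix $s\in S$. For $x\in N(s)\cap U$ put
$$t_x=\frac{w(x)}{w(s)},\qquad z_x=\frac{W(x)}{w(s)},\qquad u_x=(1+t_x-z_x)^+.$$
Then $z_x\ge\max(1,t_x)$, so $0\le u_x\le1$.

Suppose that $x,y\in N(s)\cap U$ are distinct and nonadjacent. We can add both to $S$ after removing their neighbors in $S$, whose total weight is at most $W(x)+W(y)-w(s)$. Maximality gives $t_x+t_y\le z_x+z_y-1$. It follows that $u_x+u_y\le1$.

Consequently, for $0<\sigma<1/2$, the sets $K_\sigma=\{x:u_x\ge1-\sigma\}$ and $T_\sigma=\{x:u_x>\sigma\}$ form a full pair in $N(s)$. Therefore
$$\sum_x u_x=\int_0^{1/2}\big(|K_\sigma|+|T_\sigma|\big)\,d\sigma\le q.$$
By (3), the charge $\sum_x1/z_x$ received by $s$ is at most $q/2+\sum_x\psi(t_x)$. Since $\psi>0$, we obtain
$$|U_\alpha\cap H|\le\sum_{s\in S_\alpha\cap H}C(s),\qquad\text{where}\quad C(s)=1+\frac q2+\sum_{x\in N(s)\cap H}\psi\Big(\frac{w(x)}{w(s)}\Big).$$

The number $C(s)$ depends neither on $\alpha$ nor on the outcome. Take expectations, sum over $\alpha$, and apply (2) to each edge within $H$. This gives
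$$\sum_{v\in H}|L(v)|\le\tau^*\sum_{s\in H}C(s)\le\tau^*\Big(\gamma\,e(H)+\big(1+\tfrac q2\big)|H|\Big).$$
Now (1) yields $\tau^*\ge\tau$. ∎

## 3. A minimal counterexample

Fix a sufficiently large integer $D$, and put
$$h=\lfloor D/2\rfloor,\qquad \ell=\lceil D/2\rceil-1,\qquad k=D+h=\lfloor3D/2\rfloor.$$
We will use the relations
$$D=h+\ell+1,\quad \ell\le h\le\ell+1,\quad k\ge3\ell+1,\quad 2D-k=\ell+1,\quad 3D\le2k+1.$$

A face is *short* if it is incident with at most $D$ vertices, and *long* otherwise. Two distinct vertices of a face $f$ *conflict on $f$* if $f$ is short, or if they are joined by a facial walk of $f$ with at most $\ell$ edges. They *conflict* if they conflict on some face. From now on, a *coloring* uses colors from $\{1,\dots,k\}$ and gives conflicting vertices distinct colors.

Suppose that Theorem 1 fails for $D$. Let $G$ be a connected plane graph with no coloring and with $|V(G)|+|E(G)|$ minimum. Let $\Gamma$ be the graph on $V(G)$ whose edges are the conflicting pairs. Clearly $|V(G)|>k$.

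**Lemma 4.** *No boundary walk of $G$ visits a vertex twice.*

*Proof.* Suppose that a face $f$ has two corners at $v$. Draw a simple closed curve through these corners that meets $G$ only in $v$ and otherwise lies in $f$. It splits $G$ into connected subgraphs $G_1,G_2$ that share only $v$ and each have an edge. The boundary walk of $f$ is a concatenation $W_1W_2$, where $W_i$ is a boundary walk of $G_i$. Every other face of $G$ is a face of $G_1$ or of $G_2$.

Omitting $W_{3-i}$ does not lengthen facial walks or enlarge faces. So vertices of $G_i$ that conflict in $G$ also conflict in $G_i$. By minimality we can color both graphs, and we may give $v$ the color $k$ in both.

Call a conflicting pair $x\in V(G_1)-v$, $y\in V(G_2)-v$ a *cross pair*, and forbid the corresponding ordered pair of colors. Both $x$ and $y$ conflict with $v$, so neither has color $k$. No permutation of the other $k-1$ colors in $G_2$ produces a coloring of $G$. Hence (H) gives nonempty sets $A,B$ with $|A|+|B|\ge k$ and all of $A\times B$ forbidden.

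If $f$ is short, then $|A|+|B|\le D-1<k$, a contradiction.

If $f$ is long, each cross pair is joined by a walk with at most $\ell$ edges through one of the two corners. So there are at most $2\binom\ell2$ cross pairs, and they involve at most $2\ell$ vertices on each side. Thus $|A|,|B|\le2\ell$. Since $k\ge3\ell+1$, both sets have size at least $\ell+1$. This contradicts $|A||B|\le2\binom\ell2$. ∎

It follows that $G$ has no loops, has minimum degree at least 2, and has every face bounded by a cycle. Each edge lies on two distinct faces. Write $|f|$ for the length of $f$. On a face $f$, a vertex conflicts with at most $\min(|f|,D)-1$ others.

Call a face $f$ *major* if $|f|>D/2$, and *minor* otherwise.

**Lemma 5.**

1. *For every vertex $v$, the graph $\Gamma-v$ is $k$-colorable. In particular, $\Gamma$ has minimum degree at least $k$.*
2. *Every face has length at least 3, and no two minor faces share an edge.*

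*Proof.* For (1), contract an edge $uv$ and call the new vertex $u$. All conflicts between vertices other than $v$ persist, so minimality applies.

For (2), deleting one edge of a face of length 2 preserves all conflicts. So does deleting an edge shared by two minor faces, because the merged face is short. Either deletion would give a smaller connected counterexample. ∎

A *2-vertex* is a vertex of degree 2 in $G$. It lies on exactly two faces. For distinct faces $f,g$, the *bundle* $B(f,g)$ is the set of 2-vertices lying on both. The next lemma shows that a bundle cannot be spread out along its faces.

**Lemma 6.** *Any two vertices of $B(f,g)$ are at distance at most $\ell$ along the boundary of $f$, and also along the boundary of $g$.*

*Proof.* Let $x,y\in B(f,g)$ be distinct. Orient the boundary of $f$, and let $e,e'$ be the edges leaving $x,y$. Both edges lie on $f$ and on $g$. A closed curve through $f$ and $g$ crossing only $e,e'$ separates $G-\{e,e'\}$ into two connected graphs $G_1,G_2$.

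Deleting $e,e'$ splits the boundary of $f$ into paths $P_i\subseteq G_i$, and the boundary of $g$ into paths $Q_i\subseteq G_i$, for $i=1,2$. The paths $P_i$ and $Q_i$ have the same ends.

Call a path *large* if it has at least $\ell+1$ vertices. If for some $i$ neither $P_i$ nor $Q_i$ is large, then extending these paths by $e$ or $e'$ gives the required $x$–$y$ paths. So suppose that each side has a large path.

Form $G_i'$ from $G_i$ by replacing the other side with a single edge, possibly a loop, between the ends of $P_i$. This graph is smaller than $G$ and preserves all conflicts within $V(G_i)$. Color $G_1'$ and $G_2'$. Forbid the ordered pair of colors of each conflicting pair in $V(G_1)\times V(G_2)$. Since $G$ has no coloring, (H) gives nonempty sets $A,B$ with all of $A\times B$ forbidden and
$$|A|+|B|\ge k+1.\tag{4}$$

Define the *$f$-load* of a color $\alpha$ to be the number of vertices of $P_2$ that conflict on $f$ with some vertex of $P_1$ colored $\alpha$. Define the $g$-load in the same way, using $Q_1$ and $Q_2$. For each $\alpha\in A$, the two loads sum to at least $|B|$.

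Write $P_1=v_1\dots v_a$. We claim the following, and likewise for $Q_1$ and $g$.

* **(a)** If $P_1$ is large, then every $f$-load is at most $h$.
* **(b)** If $P_1$ is not large, then every $f$-load is at most $D-a$, and at most $a$ colors have a nonzero $f$-load.

For (a), if $f$ is short, then $P_2$ has at most $D-\ell-1=h$ vertices. If $f$ is long, let $v_i$ and $v_j$ be the first and last vertices of $P_1$ colored $\alpha$. Then $a-j+i\ge\ell+1$. For $i=j$, this holds because $P_1$ is large. For $i<j$, it holds because $v_i,v_j$ are joined in $G_1'$ by a facial walk with $a-j+i$ edges. So the load is at most
$$(\ell+1-i)^++(\ell-a+j)^+\le\ell\le h.$$

For (b), the vertices of $P_1$ pairwise conflict on $f$. So they have distinct colors, and each conflicts on $f$ with at most $(D-1)-(a-1)$ vertices of $P_2$.

Suppose that $|B|>2h$. By (a), the paths $P_1,Q_1$ are not both large. By symmetry, assume that $Q_1$ is large and $P_1$ is not. Every color of $A$ then has a nonzero $f$-load. Hence $|A|\le a$ and $|B|\le D-a+h$, contrary to (4).

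Thus $|B|\le2h$. Exchanging the two sides gives $|A|\le2h$. From $(2h-|A|)(2h-|B|)\ge0$ and (4) we get
$$|A||B|\ge2h(k+1-2h)=2h(\ell+2).$$
However, the number of pairs in $V(P_1)\times V(P_2)$ that conflict on $f$ is at most $\lfloor D^2/4\rfloor=h(\ell+1)$ if $f$ is short, and at most $\ell(\ell+1)$ if $f$ is long. The same bounds hold for $g$. So $|A||B|\le2h(\ell+1)$, a contradiction. ∎

We record three consequences.

* **(B1)** If two 2-vertices of a face $f$ conflict, then they conflict on $f$.
* **(B2)** Every bundle is a clique of $\Gamma$ with at most $\ell$ vertices.
* **(B3)** Both faces at a 2-vertex are major.

Statement (B1) and the clique property are immediate from Lemma 6. For $x\in B(f,g)$, count the closed neighborhood of $x$ in $\Gamma$. Lemmas 5 and 6 give
$$k+1\le\min(|f|,D)+\min(|g|,D)-|B(f,g)|.$$
This yields $|B(f,g)|\le2D-k-1=\ell$ and $|f|,|g|\ge h+2$, which proves (B2) and (B3).

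The following elementary fact supplies non-conflicting pairs on long faces.

**Lemma 7.** *Let $r$ be a positive integer, and let $\emptyset\ne K\subseteq T$ be vertex sets of a cycle of length at least $2r+2$. If every vertex of $K$ is within distance $r$ of every vertex of $T$, then $|K|+|T|\le2r+2$.*

*Proof.* Number the cycle so that $0\in K$. Then $T\subseteq\{-r,\dots,r\}$. For $1\le j\le r$, the vertices $-j$ and $r+1-j$ are at distance $r+1$. If one of them is in $K$, the other is not in $T$. So each of these $r$ pairs contributes at most 2 to $|K|+|T|$. The vertex $0$ contributes 2. ∎

**Lemma 8.** *Let $p$ be an integer with $0\le p\le D$, and let $f_1,f_2,f_3$ be distinct faces of length at most $D+p$. Then the bundles*
$$B_1=B(f_2,f_3),\qquad B_2=B(f_1,f_3),\qquad B_3=B(f_1,f_2)$$
*contain at most $D+8p$ vertices in total.*

*Proof.* Suppose that their union $R$ has more than $D+8p$ vertices. Color $\Gamma-R$ by Lemma 5. We extend this coloring to $R$. Note that vertices of $R$ conflict only with vertices on the three faces.

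**Repeating colors.** If all three faces are short, skip this stage. Otherwise fix a long face $f$ among them. In one *step*, we choose a color that appears on none of the three faces, and give it to two uncolored, non-conflicting vertices of $f$. We stop after $3p$ steps, or earlier if there is no such color.

At least $D+2p+1$ vertices remain uncolored throughout. By (B2), at least $D+1-\ell\ge\ell+2$ of them lie on $f$. Since $|f|\ge2\ell+2$, Lemma 7 with $K=T$ and $r=\ell$ shows that two of these are at distance more than $\ell$ on $f$. By (B1) they do not conflict. So the required pair always exists.

**Counting colors.** Suppose that $j$ steps were made. Let $m\ge D+2p+1$ be the number of uncolored vertices, of which $m_i$ lie in $B_i$. Let $C_i$ be the set of colors now appearing on $f_i$. Each step repeats a color on $f$, so
$$|C_i|\le D+p-(m-m_i),\qquad \sum_i|C_i|\le\sum_i|f_i|-2m-j.$$

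Let $z$ be the number of colors lying in at least two of the sets $C_i$. We claim that $z\le k-m$. If all three faces are short, or if $j=3p$, then $2z\le3D-2m$, and the claim follows by integrality. Otherwise every color lies in some $C_i$. Since $m\ge3p+1$, we then have
$$z\le\sum_i|C_i|-k\le3D+3p-2m-k\le k+1+3p-2m\le k-m.$$

**Hall's condition.** Give each uncolored vertex the list of colors that appear on neither of its two faces. Let $H$ be a nonempty set of uncolored vertices.

If $H$ meets all three bundles, then the union of its lists contains every color that lies in at most one $C_i$. There are $k-z\ge m\ge|H|$ such colors.

Otherwise we may assume that $H\subseteq B_1\cup B_2$ and that $H$ meets $B_1$. The list of a vertex in $B_1$ has size at least
$$k-|C_2|-|C_3|\ \ge\ (m-m_3)+(m-m_2)-(\ell+1)-2p\ \ge\ m-m_3\ \ge\ |H|,$$
where we used $m_2\le\ell$ and $m\ge D+2p+1$.

By Hall's theorem, the uncolored vertices can be given distinct colors from their lists. This colors $G$, a contradiction. ∎

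Let $n$ be the number of 2-vertices, and let $N$ be the number of major faces.

**Lemma 9.** *We have $\sum_{v:\deg v\ge3}\deg v\le18N$. Consequently $n>0$, $N\le5n/D$, and $\sum_{f\text{ major}}|f|\le2n+18N$.*

*Proof.* Let $N'$ be the number of minor faces. Euler's formula gives
$$\sum_v(\deg v-2)=2(N+N')-4.$$
By Lemma 5 and (B3), each minor face has at least three vertices, all of degree at least 3, and a vertex of degree $d$ lies on at most $\lfloor d/2\rfloor$ minor faces. Hence
$$\sum_{v:\deg v\ge3}\Big(\deg v-2-\tfrac23\big\lfloor\tfrac{\deg v}2\big\rfloor\Big)\le2N.$$
For $d\ge3$ we have $d-2-\frac23\lfloor d/2\rfloor\ge d/9$, which proves the first assertion.

It follows that $ND/2\le\sum_{f\text{ major}}|f|\le2n+18N$. For $D\ge180$ this gives $N\le5n/D$. Finally, $N\ge1$ by Lemma 5, so $n>0$. ∎

## 4. The block graph

All asymptotic notation refers to $D\to\infty$ and is uniform in $G$. Put
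$$b=\lceil\sqrt D\,\rceil,\qquad q=D/b+32.$$

A *block* is the vertex set of a path of $G$ consisting of exactly $b$ 2-vertices. Each block lies in one bundle.

Given a family of disjoint blocks, call a vertex of $G$ *covered* if it lies in one of them. The *block graph* $J$ has these blocks as its vertices. Two blocks are adjacent if a vertex of one conflicts with a vertex of the other.

**Lemma 10.** *There is a family of disjoint blocks that covers $n'=(1-o(1))n$ vertices and for which every component of $J$ has at most $2D^2$ blocks.*

*Proof.* By (B2), $G$ is not a cycle. So, by Lemma 9, the 2-vertices induce a disjoint union of at most $9N$ paths. Cut each path into blocks, leaving fewer than $b$ of its vertices uncovered. This loses at most $9Nb=o(n)$ vertices.

Partition the vertices of each major face into boundary paths, called *arcs*. Use one arc if the face has fewer than $2D$ vertices. Otherwise use arcs with between $D$ and $2D$ vertices. By Lemma 9 there are $O(n/D)$ arcs.

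Let $\mathcal A$ be the graph on the arcs in which two arcs are adjacent if they are consecutive on a face or share a 2-vertex. This graph is planar. To see this, draw a closed curve just inside each major face, place one node on it for each arc, and join each node to the 2-vertices of its arc. Then erase the edges of $G$ and suppress the 2-vertices.

Apply (S) to $\mathcal A$ with $M=D$. It removes $O(n/D^{3/2})$ arcs. Discard every block that meets a removed arc. This loses at most $2D+2b$ vertices for each removed arc, and so $o(n)$ vertices in total.

Each vertex that is still covered lies in two remaining arcs, and these are adjacent in $\mathcal A$. If two covered vertices conflict on $f$, then their arcs on $f$ are equal or consecutive. Therefore the vertices covered by one component of $J$ lie in the arcs of one remaining component of $\mathcal A$. Those arcs contain at most $2D^2$ vertices. ∎

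Fix such a family. For a block $X$ on a face $f$, let $N_f[X]$ be the set of blocks on $f$ that are equal or adjacent to $X$. We have
$$b\,|N_f[X]|\le\min(|f|,D)+3b.\tag{5}$$
This is clear if $f$ is short. If $f$ is long, then by (B1) each of these blocks meets the stretch of at most $2\ell+b$ vertices within distance $\ell$ of $X$ along $f$, and (5) follows.

**Lemma 11.** *The graph $J$ is $q$-thin.*

*Proof.* We first prove the following claim.

*Claim.* Let $(K,T)$ be a full pair of $J$. Suppose that all blocks of $T$ lie in the three bundles determined by three distinct faces, and that $K$ has blocks in at least two of these bundles. Then $|K|+|T|\le2q$.

Put $r=\ell+2b$. If all three faces have length at most $2r+1\le D+4b$, then Lemma 8 with $p=4b$ gives $|T|\le q$, and the claim follows.

Otherwise one of the faces, say $f$, has length at least $2r+2$. Then $f$ is long, and $K$ has a block on $f$. By (B1), vertices of equal or adjacent blocks on $f$ are within distance $r$ along $f$. Apply Lemma 7 to the union of the blocks of $K$ on $f$ and the union of the blocks of $T$ on $f$. It shows that the two bundles on $f$ contribute at most $(2r+2)/b\le q$ to $|K|+|T|$. By (B2), the third bundle contributes at most $2\ell/b\le q$. This proves the claim.

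Now let $X$ be a block in $B(f,g)$. Partition its neighbors into three sets:

* $C$, the neighbors on both $f$ and $g$;
* $Y$, the neighbors on $f$ but not on $g$;
* $Z$, the neighbors on $g$ but not on $f$.

By (5), both $|C|+|Y|$ and $|C|+|Z|$ are at most $q$. Let $(K,T)$ be a full pair with $T\subseteq C\cup Y\cup Z$.

If $K\subseteq C$, then $|K|+|T|\le2|C|+|Y|+|Z|\le2q$. So by symmetry we may assume that $K\cap Y\ne\emptyset$. We may also assume that $T\cap Z\ne\emptyset$, since otherwise $|T|\le q$.

A block of $Y$ and a block of $Z$ can be adjacent only if they share a face other than $f$ and $g$. Every block of $K\cap Y$ is adjacent to every block of $T\cap Z$. So there is a single face $f'$ such that the blocks of $K\cap Y$ lie in $B(f,f')$ and the blocks of $T\cap Z$ lie in $B(g,f')$.

If $K\cap Z\ne\emptyset$, then all blocks of $T\cap Y$ also lie in $B(f,f')$, and the claim applies to $(K,T)$.

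If $K\cap Z=\emptyset$, then $K'=K\cup(T\cap Z)$ is a clique, by (B2) and the definition of a full pair. The claim applied to $(K',K')$ gives $|K'|\le q$. Hence
$$|K|+|T|=|K'|+|T\setminus Z|\le2q.\qquad∎$$

For a block $X$, let $\rho(X)$ be the number of uncovered vertices of $G$ that conflict with some vertex of $X$.

**Lemma 12.** *We have*
$$\sum_{X\in V(J)}\rho(X)=o(D)\,|V(J)|\qquad\text{and}\qquad b\,|E(J)|\le\Big(\frac{11}{12}+o(1)\Big)D\,|V(J)|.$$

*Proof.* Recall that $b|V(J)|=n'=(1-o(1))n$.

There are at most $2(n-n')+18N=o(n)$ incidences between uncovered vertices and faces. On any one face, a vertex conflicts with vertices of at most $D/b+2$ blocks. This gives the first estimate.

Let $\mu_1,\dots,\mu_s$ be the numbers of covered vertices in the nonempty bundles. These bundles correspond to the edges of a simple subgraph of the dual of $G$ whose vertices are the major faces. Hence $s\le3N$. Since $(\mu_i-D/6)^2\ge0$, we have
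$$\sum_i\mu_i^2\ge\sum_i\Big(\frac{D\mu_i}3-\frac{D^2}{36}\Big)\ge\frac{Dn'}3-\frac{ND^2}{12}.$$

A block $X$ in the $i$th bundle, say $B(f,g)$, has degree at most $|N_f[X]|+|N_g[X]|-\mu_i/b$. Multiply by $b^2$, sum over all blocks, and use (5):
$$2b^2|E(J)|\le\sum_{f\text{ major}}\Big(|f|\min(|f|,D)+\frac{D^2}{12}+3b|f|\Big)-\frac{Dn'}3.$$

Every major face satisfies
$$|f|\min(|f|,D)+\frac{D^2}{12}\le\frac{13}{12}D|f|.$$
This is clear for $|f|\ge D$. For $D/2<|f|\le D$, it is equivalent to $(|f|-D)(|f|-D/12)\le0$. By Lemma 9 we conclude that
$$2b^2|E(J)|\le\Big(\frac{13}{12}D+3b\Big)(2n+18N)-\frac{Dn'}3=\Big(\frac{11}6+o(1)\Big)Dn'.$$
Dividing by $2b$ gives the second estimate. ∎

## 5. Proof of Theorem 1

**Choosing the set to recolor.** Put $\tau=\frac{501}{500}b$. For $\mathcal F\subseteq V(J)$, let $i(\mathcal F)$ be the number of edges of $J$ with at least one end in $\mathcal F$, and define
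$$\Phi(\mathcal F)=\sum_{X\in\mathcal F}\Big(k-\rho(X)-\tau\big(1+\tfrac q2\big)\Big)-\tau\gamma\, i(\mathcal F).$$
By Lemma 12,
$$\frac{\Phi(V(J))}{D\,|V(J)|}\ \ge\ \frac32-\frac{501}{500}\Big(\frac12+\frac{25}{23}\cdot\frac{11}{12}\Big)-o(1)\ =\ \frac{414-413.826}{276}-o(1).$$
This is positive for large $D$.

The function $\Phi$ is additive over the components of $J$, so some component has positive value. Inside that component, choose an inclusion-minimal set $\mathcal F$ with $\Phi(\mathcal F)>0$. Then $1\le|\mathcal F|\le2D^2$.

For $X\in\mathcal F$, let $d^{\rm out}(X)$ be the number of neighbors of $X$ in $V(J)\setminus\mathcal F$. By minimality, every nonempty $H\subseteq\mathcal F$ satisfies $\Phi(\mathcal F)-\Phi(\mathcal F\setminus H)>0$. Also,
$$i(\mathcal F)-i(\mathcal F\setminus H)=e(H)+\sum_{X\in H}d^{\rm out}(X).$$
Therefore
$$\sum_{X\in H}\big(k-\rho(X)-\tau\gamma\, d^{\rm out}(X)\big)>\tau\Big(\gamma\, e(H)+\big(1+\tfrac q2\big)|H|\Big).\tag{6}$$

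**A fractional extension.** By Lemma 5, color all vertices of $G$ outside the blocks of $\mathcal F$. For $X\in\mathcal F$, let $L(X)$ be the set of colors not used on any colored vertex that conflicts with a vertex of $X$. Then
$$|L(X)|\ge k-\rho(X)-b\,d^{\rm out}(X).$$
Since $\tau\gamma\ge b$, inequality (6) shows that these lists satisfy (1) on $J[\mathcal F]$. This graph is $q$-thin by Lemma 11. Let $S_1,\dots,S_k$ be the random independent sets given by Lemma 3.

**Rounding.** Sample $S_1,\dots,S_k$ independently. For a block $X\in\mathcal F$, the number of colors $\alpha$ with $X\in S_\alpha$ is a sum of independent indicators with mean at least $\frac{501}{500}b$. By (C) with $\delta=1/501$, this number is less than $b$ with probability at most $\exp(-b/(2\cdot501^2))$. For large $D$,
$$2D^2\exp\Big(-\frac{\sqrt D}{2\cdot501^2}\Big)<1.$$
So there is an outcome in which every block of $\mathcal F$ lies in at least $b$ of the sets $S_\alpha$.

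Fix such an outcome. Give the $b$ vertices of each block $X\in\mathcal F$ distinct colors $\alpha$ with $X\in S_\alpha$. These colors lie in $L(X)$, so they are compatible with the vertices already colored. Adjacent blocks receive disjoint sets of colors, because each $S_\alpha$ is independent. We have colored $G$, a contradiction. This proves Theorem 1. ∎
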